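\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fr}{\mathfrak{r}}

\DeclareMathOperator{\GK}{GK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
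\newtheorem{propn}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Artin's conjecture for surfaces with a curve at infinity]{Artin's conjecture for noncommutative surfaces with an arbitrary curve at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Artin conjectured that a noncommutative projective surface is either birational to an order on a commutative surface, or birationally ruled over a curve. We prove this for every noetherian connected graded complex domain of cubic growth which is generated in degree one and contains a normal element of positive degree. The curve defined by that element may be reducible, non-reduced or noncommutative, and no homological hypothesis is made. We show that the reductions modulo $p$ are orders on ruled surfaces, ramified exactly on an anticanonical divisor, and that a ruling lifts to characteristic zero.
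\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a connected graded noetherian domain of Gelfand-Kirillov dimension 3. The degree zero part $D$ of its graded ring of fractions is the \textit{function field} of the noncommutative surface defined by $R$. In \cite{Ar}, Artin proposed a list of all such division algebras (see also \cite{SV} and \cite[Section 8]{LT}). Apart from those finite over their centres, the entries of the list are function fields of noncommutative projective lines, in the sense of Chan and Nyman \cite{CN2}, over function fields of curves. Removing the point scheme from such a line leaves an affine curve. Its coordinate ring is a skew polynomial ring when the defining bimodule is not simple, and otherwise is the Dedekind domain $\Lambda_{00}$ studied by Ryder \cite{Ry}. The conjecture thus predicts that these curves are the generic fibres of all genuinely noncommutative surfaces. The difficulty is to find the fibration.

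We find it whenever the surface contains a curve cut out by a normal element.

\begin{theorem}\label{main}
Let $R$ be a noetherian connected graded domain over $\C$, generated in degree one, with $\GK R=3$ and $\dim R_n=O(n^2)$. Suppose that $R$ contains a nonzero homogeneous normal element of positive degree. Then either the function field $D$ is finite over its centre, or there is a function field $K$ of a complex curve such that $D$ is one of the following:
\begin{enumerate}
\item $K(t;\sigma)$, where $\sigma$ is an automorphism of infinite order;
\item $K(t;\delta)$, where $\delta$ is a nonzero derivation;
\item the fixed ring $K(t;\sigma)^{\iota}$, where the curve is elliptic, $\sigma$ is a translation of infinite order, $\iota$ acts on the curve by $-1$, and $\iota(t)=t^{-1}$.
\end{enumerate}
\end{theorem}

This is Artin's list. The third family consists of the function fields of Sklyanin surfaces \cite{Ar,VdB,PV}, and comes from the simple non-algebraic bimodules of \cite{Ry} (c.f. \cite[Section 2]{Ra}). Applying the theorem to a Rees algebra gives an ungraded form.

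\begin{cor}
Let $A$ be a complex domain of quadratic growth, generated by a finite-dimensional subspace $V\ni1$. If $\bigoplus_n V^n/V^{n-1}$ is noetherian, then the quotient division ring of $A$ is on Artin's list.
\end{cor}

Nothing is assumed about the quotient of $R$ by the normal element. Nor is $R$ assumed to be smooth, Gorenstein or a maximal order. The normal element is needed, however: we do not prove the conjecture for surfaces without one.

Earlier evidence for the conjecture comes mostly from surfaces that are given explicitly, or that come with a candidate ruling. The regular algebras of dimension three \cite{ATV} and the surfaces obtained by blowing up ruled ones \cite{Ra} are of the first kind, and a recent search for counterexamples among algebras of elliptic helices is \cite{CN3}. Of the second kind are the surfaces with a suitable rational curve of self-intersection zero \cite{CN1}, and the domains with a locally nilpotent derivation \cite{BS}.

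Our method is reduction modulo $p$, used in a birational spirit as in \cite{BK,Pr}. Section 2 arranges that the normal element is a central element $z$ of degree one, and constructs the reductions $R_p$. Sections 3 and 5 prove the following (c.f. Proposition \ref{transfer}, Theorem \ref{PI} and Corollary \ref{prime}).

\begin{theorem}
Suppose that $D$ is not finite over its centre. For almost all $p$, the algebra $R_p$ is prime, noetherian and PI, and has the same Hilbert series as $R$.
\end{theorem}

Polynomial identities for filtered deformations in characteristic $p$ were previously obtained by Bell when the associated graded ring is a commutative domain of dimension two \cite{Be2}, and by Rains for elliptic algebras \cite{Ra2}. The final step of our argument, which passes from infinitely many PI curves to a PI surface, is in the spirit of \cite{Be1}.

The algebra $R_p$ then defines an order on a commutative surface. That noncommutative surfaces should be governed by orders with anticanonical ramification is an idea of Artin and de Jong \cite{Ar,AdJ}, and the birational geometry of tame orders is due to Chan and Ingalls \cite{CI}. Our orders may be wildly ramified, as happens already for the Weyl algebra. Section 4 therefore proves the inequalities we need in every characteristic. In Section 6 they yield the following (c.f. Theorem \ref{anti} and Corollary \ref{domain}).

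\begin{theorem}
Suppose that $D$ is not finite over its centre. There is a smooth ruled complex surface $X$, and an effective divisor $Q\equiv-K_X$, with the following property. For almost all $p$, the reduction of $D$ is a division algebra of degree $N_p\to\infty$ over the function field of $X_p$, with discriminant $(1-1/N_p)Q_p$.
\end{theorem}

On the generic fibre of a ruling of $X_p$ we obtain a noncommutative projective line. In Section 7 we show that its generators have complexity bounded independently of $p$, so that they come from $D$.

\section{Reduction modulo $p$}

Modules are right modules unless stated otherwise, and the results of this section hold on both sides.

\subsection{Models}
Let $R$ be as in Theorem \ref{main}, with normal element $g\in R_d$. Put $V=R_dg^{-1}\subset D$. Then $V^n=R_{dn}g^{-n}$, and $\bigoplus_nV^nz^n\subset D[z]$ is a twist of the Veronese ring $R^{(d)}$, so it is noetherian \cite{Zh}. We may therefore assume that $R$ is a model in the following sense.

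\begin{defn}
A \textit{model} of $D$ is a noetherian algebra $R=\bigoplus_nV^nz^n\subset D[z]$ with $\GK R=3$, where $1\in V$, $V$ generates $D$, and $h(n):=\dim V^n=O(n^2)$. We write $B=R/zR$.
\end{defn}

A Veronese ring of a model is a model. Every proper graded factor of $R$ has at most quadratic growth, so the prime ones are described by the main theorem of Artin and Stafford.

\begin{theorem}[\cite{AS}]\label{AS}
Let $S$ be an infinite-dimensional prime noetherian connected graded algebra of at most quadratic growth, generated in degree one. There are a reduced projective scheme $Y$ of dimension at most one, an automorphism $\tau$ of $Y$, an $\cO_Y$-order $\EE$ in a semisimple algebra, and an ample invertible $\EE$-bimodule $\BB$, whose two $\cO_Y$-actions differ by $\tau$, such that $S_n=H^0(\BB^{n})$ for $n\gg0$.
\end{theorem}

Here $\BB^n$ is the tensor power over $\EE$. For any such data the ring $\bigoplus H^0(\BB^n)$ is noetherian, and its finitely generated graded modules have the form $M_n=H^0(\cM\otimes\BB^n)$ for $n\gg0$, with $\cM$ a coherent $\EE$-module \cite{VdB,AS}.

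\subsection{Reductions}
Fix a nonprincipal ultrafilter on the set of primes. The phrases \textit{almost all $p$} and \textit{bounded} refer to this ultrafilter. Let $k_p=\overline{\F}_p$. The ultraproduct of the $k_p$ is algebraically closed of characteristic zero and has the cardinality of the continuum. We identify it with $\C$.

A finitely generated subring of $\C$ then maps to $k_p$ for almost all $p$, and a given nonzero element has nonzero image for almost all $p$. So a finitely presented complex object has reductions, which we denote by a subscript $p$. Conversely, a sequence of objects from a family of finite type, such as points or subvarieties of bounded degree, is the reduction of a complex object. Since $R$ is noetherian and graded, $R$ and its finitely generated graded modules are finitely presented.

\begin{propn}\label{transfer}
Let $M$ be a finitely generated graded $R$-module. For almost all $p$, the ring $R_p$ is noetherian and $\dim(M_p)_n=\dim M_n$ for all $n$. If $S$ is a prime graded factor of $R$ as in Theorem \ref{AS}, then $S_p$ agrees with $\bigoplus H^0(\BB_p^n)$ in all degrees above a fixed bound. In particular $S_p$ is prime modulo a finite-dimensional ideal.
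\end{propn}
\begin{proof}
We first treat $S$-modules. For a coherent $\EE_p$-module $\GG$, the sheaf $\GG\otimes\BB_p$ is a quotient of a sum of copies of $\GG$, up to $\tau$, because $S_1$ generates $\BB$. As $\dim Y\le1$, the vanishing of $H^1(\GG\otimes\BB_p^n)$ for one $n$ implies it for all larger $n$.

Take the first terms of a free resolution of $M$, sheafify, and reduce. The complex of sheaves stays exact. By the previous paragraph, applied to its finitely many terms and kernels, it stays exact on sections after twisting by $\BB_p^n$, for all $n\ge n_0$ with $n_0$ independent of $p$. Euler characteristics are unchanged by reduction. For the trivial module, this shows that the ring $\bigoplus H^0(\BB_p^n)$ has no generators or relations in large degree, so it agrees with $S_p$ there. For general $M$ it gives the equality of Hilbert functions for $n\geq n_0$. The finitely many remaining degrees are preserved for almost all $p$.

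For an $R$-module $M$ we have $\dim(M_p)_n\ge\dim M_n$ by semicontinuity. Reduction is right exact, so the opposite inequality passes to extensions. It therefore holds for $B$-modules, and for modules killed by a power of $z$. If $z$ is injective on $M$, it follows from
\[\dim(M_p)_n\le\sum_{j\le n}\dim(M_p/zM_p)_j=\sum_{j\le n}\dim(M/zM)_j=\dim M_n.\]
Finally, $B_p$ is filtered by finitely generated modules over finitely many rings $S_p$. So $B_p$ is noetherian, and hence so is $R_p$.
\end{proof}

Comparing Hilbert functions, we see that reduction preserves exact sequences, for almost all $p$.

\begin{lemma}\label{uniform}
There is an integer $m\geq1$ such that the following hold for almost all $p$.
\begin{enumerate}
\item The Hilbert function of a finitely generated graded module $M$ over $R$ or $R_p$ is eventually polynomial on each residue class modulo $m$. If $\GK M\ge2$, then $\dim M_n\ge n/m-O(1)$.
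\item Let $M$ be a finitely generated graded $B_p$-module with $\GK M\le1$. A general element $x\in (R_p)_m$ acts bijectively on $M$ in large degree, and $\GK B_p/xB_p\le1$.
\item The Hilbert functions of the submodules of $B_p$ of GK dimension at most one are bounded independently of $p$.
\end{enumerate}
Moreover, for each $d$ and almost all $p$, every nonzero element of $(R_p)_d$ is regular.
\end{lemma}
\begin{proof}
Consider the data of Theorem \ref{AS} for the factors of $B$ by its minimal primes. There are finitely many points at which $Y$ is singular or $\EE$ is not Azumaya. Choose $m$ such that $\tau^m$ fixes these points and the components of $Y$, and such that $-\otimes\BB^m$ fixes the simple modules at these points. Then $\BB^m$ is locally free of rank one. After replacing $m$ by a multiple, finitely many elements of $S_m$ include a local generator at each point, and $\BB^m$ has positive degree on each one-dimensional component. These properties are preserved by reduction.

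Now (1) follows from Riemann-Roch for $B_p$-modules, and in general by considering $z$-torsion and $M/zM$. For (2), note that $\tau$-orbits are finite over $k_p$, and that a general $x$ generates $\BB_p^m$ at any given finite set of points. For (3), filter $B$ so that each factor either has GK dimension at most one, or is a shift of a right ideal in a prime factor $S$ with $\GK S=2$. The ring $S_p$ has no submodule of GK dimension at most one, except in bounded degrees.

If $0\ne x\in R_d$, then $R_p/x_pR_p$ has Hilbert function $h(n)-h(n-d)$ by Proposition \ref{transfer}, and similarly on the left. So $x_p$ is regular for almost all $p$. Every sequence of nonzero elements of $(R_p)_d$ arises from such an $x$, which proves the last claim.
\end{proof}

For large $n$ divisible by $m$ we write
\begin{equation}\label{hilb}
h(n)=\tfrac12an^2+bn+c.
\end{equation}

\section{The reductions satisfy a polynomial identity}

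\begin{theorem}\label{PI}
For almost all $p$, if $\fP$ is a graded prime of $R_p$ with $\GK R_p/\fP=3$, then $R_p/\fP$ is PI.
\end{theorem}

Note that $z\notin\fP$. Let $G=R_p/(\fP+zR_p)$. By Lemma \ref{uniform}(2) we may choose in turn $w,u,y\in V_p^m$, with images $\bar w,\bar u,\bar y\in G_m$, such that $G/\bar wG$ is finite over $k_p[\bar u]$, $G/\bar uG$ is finite over $k_p[\bar y]$, and $\GK G/G\bar u\le1$. All of this is defined over a finite field $\F$. In this section $A$ denotes the resulting $\F$-form of $R_p/(\fP,z-1)$. It is a prime noetherian filtered algebra, and it suffices to show that $A$ is PI.

Let $f$ be a nonconstant polynomial over $\F$. Passing to associated graded modules shows that $A/f(w)A$ is finite over $\F[u]$. It is infinite-dimensional: the corresponding cyclic graded module has unbounded Hilbert function, while its $z$-torsion has bounded Hilbert function. Similarly $A/f(u)A$ has linear growth, so $f(u)$ is regular.

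A finitely generated $A$-module of GK dimension at most one has a good filtration $M_i$ with $\dim M_{i+1}/M_i$ bounded. We call it \textit{critical} if it is infinite-dimensional and all its proper quotients are finite-dimensional. Every such module has a finite filtration with critical and finite-dimensional factors. The same remarks apply over $A_k=A\otimes_\F k$ for $k=\F(\lambda)$.

\subsection{Curves}

\begin{lemma}\label{endo}
Let $k=\F$ or $\F(\lambda)$. Let $M$ and $M_0$ be finitely generated $A_k$-modules of GK dimension one, with $M$ finite over $k[x]$ for some $x\in A$. If $\Hom(M_0,M)$ is infinite-dimensional, then $M$ has a critical subquotient $M'$ such that $A_k/\Ann M'$ embeds in a matrix ring over a rational function field $k(\theta)$.
\end{lemma}
\begin{proof}
After filtering both modules we may assume that they are critical. A nonzero map $M_0\to M$ is then injective with finite-dimensional cokernel; let $M'$ be its image. The domain $\End M'$ has finite codimension in $\Hom(M',M)$, so it is infinite-dimensional. If it were algebraic, it would be a division ring acting on the nonzero finite-dimensional space $M'/M'x$, which is impossible. So it contains a transcendental element $\theta$, and $M'$ is torsion-free over $k[\theta]$. Since $M'$ is finite over $k[x]$, the commuting operators $x$ and $\theta$ satisfy a polynomial relation that is monic in $\theta$. Hence $M'\otimes_{k[\theta]}k(\theta)$ is finite-dimensional over $k(\theta)$.
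\end{proof}

\begin{lemma}\label{pade}
If $M$ is a critical $A$-module which is finite over $\F[u]$, then $A/\Ann M$ is prime and PI, of GK dimension one.
\end{lemma}
\begin{proof}
We construct nonzero subspaces $M^0\supset M^1\supset\cdots$ of $M$, with zero intersection, such that $M^jV^n$ lies in a subspace containing $M^j$ with codimension at most $Cn$. Here $C$ is independent of $j$ and $n$.

If $M$ is not artinian, take a strictly descending chain of submodules. Otherwise $M$ has a simple submodule $M'$. Choose a nonzero functional $\phi$ on $M'$ that vanishes on $M'u$, and put $M^j=\{x\in M'\mid\phi(xV^j)=0\}$, with $M^j=M'$ for $j<0$. These subspaces have finite codimension, and their intersection is a proper submodule of $M'$, hence zero. We have $M^jV^n\subset M^{j-n}$. The pairing defined by $\phi$ factors through $A/Au$, whose filtration has bounded steps, so $\dim M^{j-n}/M^j\le Cn$.

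Choose $0\neq x_j\in M^j$ of least filtration degree $i$. Then $M^j\cap M_{i-1}=0$ and $x_jV^n\subset M_{i+n}$. Thus
\[\dim x_jV^n\le Cn+\dim M_{i+n}/M_{i-1}\le C'(n+1),\]
with $C'$ independent of $j$. The $x_j$ have unbounded degrees. Each $V^n$ is a finite set, so after passing to a subsequence each $\Ann(x_j)\cap V^n$ is eventually constant. The limit is a right ideal $I$ such that $A/I$ has linear growth. As $I$ is finitely generated, it kills $x_j$ for all large $j$. So $\Hom(A/I,M)$ is infinite-dimensional, and Lemma \ref{endo} applies, giving a nonzero submodule of $M$.

It remains to note that every nonzero submodule $M''$ has the same annihilator as $M$. Indeed, $M\cdot\Ann M''$ is a quotient of the finite-dimensional space $(M/M'')\otimes_A\Ann M''$, so it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{PI}}
For each irreducible $f$, let $\fq_f$ be the annihilator of a critical quotient of $A/f(w)A$. That quotient is torsion-free over $A/\fq_f$ by Lemma \ref{pade}, so $f(w)$ is a zero divisor modulo $\fq_f$. For a fixed prime $\fq$ of PI type this can happen for only finitely many $f$. So there are infinitely many distinct primes $\fq_f$, and $u$ is transcendental modulo each of them.

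Let $k=\F(\lambda)$ and $U=A_k/(u-\lambda)A_k$. This module is finite over $k[y]$. As an $A$-module it is the submodule $\F(u)A$ of the quotient ring of $A$. Each $U/U\fq_f$ is nonzero and finite-dimensional over $k$, so it has a simple quotient. On this simple module $u$ has the transcendental eigenvalue $\lambda$, so its annihilator in $A$ is exactly $\fq_f$. Hence $U$ has infinitely many non-isomorphic finite-dimensional simple quotients on which $u-\lambda$ is singular, and $U/U(u-\lambda)$ is infinite-dimensional.

The filtration of $U$ has bounded steps, so the kernel of $u-\lambda$ on $U$ is infinite-dimensional too. This kernel is $\Hom(U,U)$. By Lemma \ref{endo}, $U$ has a critical subquotient $U'$ such that $A/\Ann_AU'$ is PI. A regular element of $A$ acts injectively on every submodule of $U$, hence with finite-dimensional cokernel. It therefore cannot kill $U'$. Since every nonzero ideal of $A$ contains a regular element, $\Ann_AU'=0$. \qed

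\section{Orders on surfaces in positive characteristic}

In this section $X$ is a smooth projective surface over $k_p$, with function field $Z$, and $\DD$ is a central division algebra of degree $N$ over $Z$. We fix a maximal order $\A$ in $\DD$, which is a locally free sheaf. We refer to \cite{Re} for the local theory.

\subsection{The discriminant and the reduced norm}
Let $E\subset X$ be an irreducible curve, with function field $\kappa$. The completion of $\DD$ at $E$ is a ring of $n_E\times n_E$ matrices over a division algebra of degree $e_E$, and $N=n_Ee_E$. By Tsen's theorem, the residue ring of this division algebra is a field $\tilde\kappa$, the function field of a smooth curve $\tilde E$. The ramification index and $[\tilde\kappa:\kappa]$ both equal $e_E$. Indeed, their product is $e_E^2$, and each is at most the degree of a subfield, because $\tilde\kappa/\kappa$ is a simple extension. We say that $E$ is \textit{ramified} if $e_E>1$, and \textit{totally ramified} if $e_E=N$.

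Let $\JJ_E\subset\A$ be the reflexive ideal which is the radical at $E$. Powers and products of such ideals are understood to be reflexive. The dual of $\A$ under the reduced trace is $\prod\JJ_E^{-d_E}$. The \textit{discriminant} is $\Delta=\sum\delta_EE$, where $\delta_E=d_E/e_E$. We have $\delta_E\ge1-1/e_E$, and $\delta_E=0$ if $E$ is unramified. As $c_1(\A)=-\frac12N^2\Delta$, Riemann-Roch reads
\begin{equation}\label{RR}
\chi(\A(G))=\chi(\A)+\tfrac12N^2\,G\cdot(G-K_X-\Delta).
\end{equation}

A left or right $\A$-lattice $\cL\subset\DD$ is generated by a single element at the generic point of each curve. The reduced norms of these generators define a divisor $\nu(\cL)$ with $\Nrd\cL\subset\cO(\nu(\cL))$. The norms of the product of a right lattice $\cL$ and a left lattice $\cL'$ lie in $\cO(\nu(\cL)+\nu(\cL'))$.

We use the following standard facts, which hold because the ground field is algebraically closed.

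\begin{lemma}\label{tsen}
If a homogeneous polynomial map $W\to W'$ of positive degree vanishes only at $0$, then $\dim W\le\dim W'$. If a bilinear map $W_1\times W_2\to W'$ of nonzero spaces has no zero divisors, then $\dim W'\ge\dim W_1+\dim W_2-1$.
\end{lemma}

\begin{propn}\label{psef}
The divisor $P:=\Delta+(1-1/N)K_X$ is pseudo-effective.
\end{propn}
\begin{proof}
Let $G$ be ample. Apply Lemma \ref{tsen} to $\Nrd:H^0(\A(jG))\to H^0(\cO(NjG))$ and let $j\to\infty$. By \eqref{RR} the quadratic terms of the two dimensions agree. The linear terms give $N(K_X+\Delta)\cdot G\ge K_X\cdot G$, which says that $P\cdot G\geq0$.
\end{proof}

\subsection{Negative curves}

\begin{propn}\label{curve}
Let $E$ be an irreducible curve, and let $\tilde g$ be the genus of $\tilde E$. Suppose that at some point of $E$ all simple $\A$-modules have dimension at most $n'$. Then
\[(K_X+\Delta)\cdot E\ge\frac{2\tilde g-1-E^2}{e_E}-\frac{n'}{N}.\]
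One may take $n'=n_{E'}$ for any irreducible curve $E'$ meeting $E$, including $E'=E$.
\end{propn}
\begin{proof}
Write $n=n_E$, $e=e_E$ and $\GG_j=\JJ_E^j/\JJ_E^{j+1}$. These sheaves have rank $n^2e$ on $E$, and $\GG_{j+e}=\GG_j(-E)$. Hence
\[\sum_{j=0}^{e-1}\big(\chi(\GG_j)+\chi(\GG_{-j})\big)=2\chi(\A|_E)+(e-1)n^2eE^2=-N^2\Big((K_X+\Delta)\cdot E+\frac{E^2}{e}\Big).\]
It therefore suffices to show that $\chi(\GG_j)+\chi(\GG_{-j})\le n^2(1-2\tilde g)+nn'$.

Let $\tilde\GG_j=\cO_{\tilde E}\GG_j$. This is a vector bundle of rank $n^2$ on $\tilde E$ with $\chi(\GG_j)\le\chi(\tilde\GG_j)$. Multiplication followed by the trace is a generically perfect pairing $\tilde\GG_j\times\tilde\GG_{-j}\to\cO_{\tilde E}$. It is part of the trace form of the order
\[\begin{pmatrix}\tilde\GG_0&\tilde\GG_j\\\tilde\GG_{-j}&\tilde\GG_0\end{pmatrix}\subset M_{2n}(\tilde\kappa).\]
At a point of $\tilde E$ above the given one, the trace form factors through the semisimple quotient $\prod M_{\alpha_l+\beta_l}(k_p)$. Here the $\alpha_l$ and $\beta_l$ come from the two diagonal corners, so $\alpha_l\le n'$ and $\sum\beta_l\le n$. The pairing thus has rank at most $nn'$ there. Hence $\deg\tilde\GG_j+\deg\tilde\GG_{-j}\le nn'-n^2$, and Riemann-Roch on $\tilde E$ gives the claim.

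For the last statement, $\JJ_{E'}$ is nilpotent on $\A|_{E'}$, and $\A/\JJ_{E'}$ embeds in $n_{E'}\times n_{E'}$ matrices over a field.
\end{proof}

\begin{cor}\label{negative}
If $E^2<0$ and $E$ is not a $(-1)$-curve, then $(K_X+\Delta)\cdot E\ge0$.
\end{cor}
\begin{proof}
Taking $n'=n_E$ gives the bound $(2\tilde g-2-E^2)/e_E$, which settles the case of smooth $E$. If $E$ has a point of multiplicity $\mu\ge2$, blow it up, with strict transform $E'$ and exceptional curve $E_1$. Apply Proposition \ref{curve} to both curves with $n'=n_E$. The pullback of $E$ is $E'+\mu E_1$, so $(K_X+\Delta)\cdot E\ge(\mu^2-E^2-2-\mu)/e_E>0$.
\end{proof}

\subsection{Wild ramification}

\begin{propn}\label{wild}
Let $q$ be the inseparable degree of $\tilde\kappa/\kappa$ at a curve $E$. Then
\[\delta_E=\frac{d'+1}{q}-\frac1{e_E}\]
for an integer $d'\geq2q-2$. If $q=1$ then $d'=0$. If $q>1$, then either $d'\ge3q-3$ or $p$ divides $d'+2$.
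\end{propn}
\begin{proof}
Work in the complete division algebra at $E$, with radical $J$. Lift the separable part of $\tilde\kappa/\kappa$ to an unramified subfield $L$, with valuation ring $\cO_L\cong\kappa_s[[T]]$. The centraliser $\DD'$ of $L$ has degree $q$ over $L$. Let $\cO'$ be its valuation ring, $J'$ its radical, and $J'^{-d'}$ the dual of $\cO'$. Since $\cO_L$ is \'etale over the base, $J^{-j}=(J^{-j}\cap\DD')\oplus[\cO_L,J^{-j}]$, and $J^{-j}\cap\DD'=J'^{-\lfloor jq/e_E\rfloor}$. The reduced trace kills commutators, so $d_E+1=(d'+1)e_E/q$. This is the stated formula, and $d'=0$ if $q=1$.

Let $q>1$. Let $x\in\cO'$ lift a generator of $\tilde\kappa/\kappa_s$, and let $y$ generate $J'$. The $x^iy^j$ with $0\le i,j<q$ form an $\cO_L$-basis of $\cO'$, and the discriminant of the trace form has valuation $qd'$. Since $\tilde\kappa/\kappa_s$ is purely inseparable, $[y,x]\in J'^2$.

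Extend scalars to $\bar\kappa[[T]]$, where the algebra splits, and choose a stable lattice $M$ of rank $q$. The extended order is local, with radical generated by $y$ and $x-\xi$ for some $\xi\in\bar\kappa$. A composition series of $M/TM$ thus has one-dimensional factors. Extend it to a periodic chain of lattices $M_j$, and let $\fr$ be the radical of its stabiliser. Then $x-\xi,y\in\fr$, and elements of $\fr^l$ have trace of valuation at least $l/q$. Using the basis $(x-\xi)^iy^j$ we obtain
\[qd'\ge\frac2q\sum_{i,j}(i+j)=2q(q-1).\]

Suppose that $[y,x]\in J'^3$. The determinant of $y$ has valuation one, so $yM_j=M_{j+1}$. The operator $(x-\xi)y^{-1}$ acts on each $M_j/M_{j+1}$ by a scalar, and these scalars are all equal, to $\gamma$ say, because $[y,x]\in\fr^3$. So $x-\xi-\gamma y\in\fr^2$. Using the basis $(x-\xi-\gamma y)^iy^j$ we obtain $qd'\ge3q(q-1)$.

Suppose instead that $[y,x]$ generates $J'^2$, and put $l=-d'-1$. For $\alpha\in\cO_L[x]$ we have
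\[[\alpha y^{l-1},x]\equiv(l-1)\alpha[y,x]y^{l-2}\pmod{J'^{l+1}}.\]
If $p\nmid l-1$, then $J'^l$ is spanned by commutators and $J'^{l+1}$. This gives $\Trd J'^{l}\subset\cO_L$, contrary to the definition of $d'$. So $p\mid d'+2$.
\end{proof}

\section{The centres of the reductions}

From now on we assume that $D$ is not finite over its centre. By Kaplansky's theorem it satisfies no polynomial identity. We omit the subscript $p$ on objects that exist only in characteristic $p$, and on reductions of complex varieties.

\subsection{The limit surface}
Choose a graded prime $\fP$ of $R_p$ with $\GK R_p/\fP=3$. By Theorem \ref{PI}, the quotient ring of $R_p/(\fP,z-1)$ is a central simple algebra $\Sigma=M_s(\DD)$. Here $\DD$ is a division algebra, of degree $N$ over its centre $Z$.

If $x\in R$ is homogeneous and nonzero, then $\GK R_p/x_pR_p\le2$, so $x_p$ is regular modulo $\fP$. Hence $D$ embeds in the ultraproduct $\Sigma^*$ of the $\Sigma$, and $sN$ is unbounded. A finite-dimensional subspace of $D$ reduces, for almost all $p$, to a subspace of the same dimension whose nonzero elements are invertible. So Lemma \ref{tsen} applies to the reduced norm on it.

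The trace ring of $R_p/\fP$ is finite over $R_p/\fP$, and is finite over its own centre, which is affine \cite[13.9.11]{MR}. Let $T$ be the normalisation of this centre. Then $X'=\Proj T$ is a normal projective surface with function field $Z$. Let $\cR\supset R_p/\fP$ be maximal among the graded $T$-orders in $\Sigma[z^{\pm1}]$. It is finite over $R_p$ on both sides. As $R_p$ is generated in degree one, $\cR$ is strongly graded locally on $X'$. Its degree zero part is a reflexive sheaf of orders $\A'$ on $X'$.

In codimension one, the graded radical of $\cR$ has left order $\cR$, by maximality. So the radical of $\A'$ has left order $\A'$, and $\A'$ is hereditary there \cite[Section 39]{Re}. Write $c_1(\A')=-\frac12(sN)^2\Delta'$. Then $\Delta'\ge\Delta$, with equality if $\A'$ is maximal.

Let $H$ be the divisor of $\Nrd z=z^{sN}$. It is an ample $\mathbb Q$-divisor, and $\Nrd\cR_n\subset H^0(X',nH)$. For sufficiently large and divisible $n$, Riemann-Roch gives
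\begin{equation}\label{RRR}
\dim\cR_n=\tfrac12H^2n^2-\tfrac12sN\big((K_{X'}+\Delta')\cdot H\big)n+\chi(\A').
\end{equation}
The rings $\cR$ and $R_p/\fP$ share a nonzero ideal, so their Hilbert functions have the same leading term. Hence $H^2\le a$.

\begin{propn}\label{limit}
The norms of the elements of $(R_p)_m$ generate $\cO(mH)$. Moreover $H^2=a$, and the pairs $(X',H)$ are the reductions of a single complex pair.
\end{propn}
\begin{proof}
Away from $H$ we use $z^m$. At a point of $H$, with homogeneous ideal $\mathfrak p\subset T$, the module $\cR/\mathfrak p\cR$ is a $B_p$-module of GK dimension one. By Lemma \ref{uniform}(2), a general element of $(R_p)_m$ is a unit of $\cR$ at that point.

For $l$ divisible by $m$, let $Z_l\subset Z$ be generated by the norms of elements of $V_p^l$. These norms define a finite morphism from $X'$ to a projective space. Its image has function field $Z_l$ and degree $l^2H^2/[Z:Z_l]$. So the indices $[Z:Z_l]$ are bounded, and they decrease with $l$. Choose $l$ such that $Z_{jl}=Z_l$ for each $j$ and almost all $p$.

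The image has bounded degree, so its normalisation, with the hyperplane class, is the reduction of a complex pair $(Y,L)$. Lemma \ref{tsen} gives $h(jl)\le h^0(Y,jL)$ for each $j$. Letting $j\to\infty$, we get $al^2\le L^2=l^2H^2/[Z:Z_l]$. Hence $H^2=a$, $Z_l=Z$ and $X'=Y$.
\end{proof}

\begin{cor}\label{prime}
For almost all $p$ we have $\fP=0$.
\end{cor}
\begin{proof}
Since $H^2=a$, we have $\GK\fP\le2$. So $\fP/z\fP$ is a submodule of $B_p$ of GK dimension at most one. By Lemma \ref{uniform}(3), $\dim\fP_n\le Cn$ with $C$ independent of $p$. Choose $d$ with $h(d)-1>Cd$. For almost all $p$, the nonzero elements of $(R_p)_d$ are regular. If $\fP_n\ne0$, then Lemma \ref{tsen} gives $\dim\fP_{n+jd}\ge j(h(d)-1)$ for all $j$, a contradiction.
\end{proof}

Let $\pi:X\to X'$ be the minimal resolution, and write $H$ also for its pullback. Proposition \ref{psef} and a comparison of \eqref{hilb} with \eqref{RRR} give
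\begin{equation}\label{ineq}
\frac{K_X\cdot H}{N}\le(K_X+\Delta)\cdot H\le(K_{X'}+\Delta')\cdot H\le-\frac{2b}{sN}.
\end{equation}
Also $h(n)\le h^0(X,nH)$ by Lemma \ref{tsen}, so
\begin{equation}\label{bbound}
b\le-\tfrac12K_X\cdot H.
\end{equation}
We call a complex curve $E$ \textit{small} if $n_E$ is bounded.

\begin{lemma}\label{small}
Every component $E$ of $H$ on $X'$ satisfies $sn_E\le am$. Consequently $s$ is bounded, $N$ is unbounded, $E$ is small, and $X$ is birationally ruled.
\end{lemma}
\begin{proof}
The hereditary order $\A'$ at $E$, modulo its radical, has length $sn_E$. So $\cR/z\cR$ has a chain of submodules with $sn_E$ factors of GK dimension two. Its Hilbert function is $an$ on average, and Lemma \ref{uniform}(1) gives the bound. In particular $E$ is ramified, so $\Delta\cdot H\ge1/2m$. By \eqref{ineq} we have $K_X\cdot H<0$. As $H$ is nef, $X$ is ruled by the classification of surfaces.
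\end{proof}

\subsection{Normalisation}
A \textit{finite extension} of $R$ is a graded ring $R^{(d)}\subset R'\subset D[z^{\pm d}]$, for some $d$, which is finite over $R^{(d)}$ on both sides. Some Veronese ring of $R'$ is a model. For large divisible $n$ we write $\dim R'_n=\frac12an^2+b(R')n+O(1)$.

The finitely many relations expressing that $R'$ is a ring and a finite module hold modulo $p$. So the reductions of elements of $R'$ are integral over $T$, and the proof of \eqref{bbound} shows that $b(R')\le-\frac12K_X\cdot H$. If $R'\subset R''$ are finite extensions with the same $d$, and $\GK R''/R'=2$, then $b(R'')\ge b(R')+1/m$. This follows from Lemma \ref{uniform}(1), applied to $(R''/R')\otimes_{R^{(d)}}R$.

Choose $R'$ with $b(R')$ within less than $1/m$ of the supremum, and replace $R$ by a Veronese ring of $R'$ that is a model. We may thus assume:
\begin{equation}\label{star}
\text{every finite extension $R'\supset R^{(d)}$ has $\GK R'/R^{(d)}\le1$.}
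\end{equation}
We repeat the constructions of Section 5.1 for this model.

At a component of $H$, the invertible ideal $\cR_1$ is a power of the radical of $\A'$, and $\A'$ has at most $am$ blocks. So if $d$ is divisible by every integer up to $am$, then $\cR_d$ normalises every maximal order containing $\A'$. After passing to $R^{(d)}$, which preserves \eqref{star}, we may therefore choose $\cR$ so that \textit{$\A'$ is a maximal order}.

\begin{propn}\label{normal}
For almost all $p$ we have $\GK\cR/R_p\le1$. Hence
\[b=-\tfrac12sN(K_X+\Delta)\cdot H\qquad\text{and}\qquad\chi(\A')\ge c.\]
\end{propn}
\begin{proof}
For graded lattices, write $U\lesssim U'$ if $\GK(U+U')/U'\le1$, and $U\sim U'$ if this holds in both directions. For bimodules that are finite on both sides these relations respect products, since a factor of GK dimension at most one is killed on each side by an ideal $J$ with $\GK R_p/J\le1$.

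\textit{Step 1.} Let $\cR$ be any maximal graded order containing $R_p$. By \eqref{RRR} and \eqref{ineq}, the linear coefficient of the Hilbert function of $\cR/R_p$ is bounded. So there is a bound $r$, independent of $p$, on the number of factors of GK dimension two in a chain of left or right submodules of $\cR/R_p$.

Let $W$ be a nonzero subquotient bimodule with no submodule of GK dimension at most one. Suppose that all its nonzero subbimodules have the same right annihilator $\fq$. Then $\fq$ is prime, $\GK R_p/\fq=2$, and $W$ is torsion-free over $R_p/\fq$. Independent left ideals of $R_p/\fq$ give independent left submodules of $W$, so $R_p/\fq$ has Goldie rank at most $r$. If $z\notin\fq$, then $R_p/(\fq,z-1)$ has GK dimension one. By \cite{SSW} and Tsen's theorem, it satisfies the standard identity of degree $2r$.

Let $g\ne0$ be a homogeneous value of this standard polynomial on $R$, and put $I=RzgR$. We have shown that $I_p\subset\fq$ in all cases. The same argument applies on the left, so $I_p^r\cR\lesssim R_p$.

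\textit{Step 2.} Let $\fq'$ be a nonzero graded prime of $R$, and let $O(\fq')=\{x\mid x\fq'\subset\fq'\}$. A presentation of the right module $\fq'$ exhibits $O(\fq')$ as the kernel of a map of finitely generated left modules. So its reduction is $O(\fq'_p)$, which lies in some maximal graded order. By Step 1 and Proposition \ref{transfer}, $I^rO(\fq')\lesssim R$.

A finitely generated graded $R$-module of GK dimension at most one has nonzero annihilator. Indeed, its $z$-torsion is killed by a power of $z$, and the quotient comes from a finite-dimensional module over $R/(z-1)$. Hence $xO(\fq')\subset R$ for some $x\ne0$, and $O(\fq')$ is also finite on the right. By \eqref{star}, $O(\fq')\sim R$. Therefore $O(\fq'_p)\sim R_p$.

\textit{Step 3.} Suppose that $\GK\cR/R_p=2$. Divide $\cR/R_p$ by its largest submodule of GK dimension at most one, and choose a subbimodule $W$ of the quotient as in Step 1. Let $U\subset\cR$ be its preimage. Then $U\fq\lesssim R_p$ and $U\not\sim R_p$. As $\fq\supset I_p$, it contains the reduction of one of the finitely many primes $\fq'$ minimal over $I$. By Proposition \ref{transfer}, $\fq$ agrees with $\fq'_p$ in large degree.

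Since $\fq$ is prime, either $U\fq\sim\fq$ or $U\fq\sim R_p$. In the first case $U\lesssim O(\fq'_p)\sim R_p$. In the second, the chain $U^j\subset\cR$ stabilises, and multiplying $U^{j+1}=U^j$ by $\fq^j$ gives $U\sim R_p$. Both are contradictions.

The last assertions follow by comparing \eqref{hilb} and \eqref{RRR}.
\end{proof}

\section{The discriminant is anticanonical}

\begin{defn}
A smooth complex projective surface $Y$ birational to $X$ is \textit{good} if the divisor $P=\Delta+(1-1/N)K_Y$ satisfies $P\cdot G=O(1/N)$ for every divisor $G$ on $Y$.
\end{defn}

As $P$ is pseudo-effective, it suffices to bound $P\cdot G$ from above for one ample $G$. On a good surface $\Delta$ has bounded degree, so its support is the reduction of a complex curve.

\begin{lemma}\label{good}
The surface $X$ is good. Goodness is preserved by contracting a $(-1)$-curve, and by blowing up a point on a small curve.
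\end{lemma}
\begin{proof}
We have $P=K_X+\Delta-K_X/N$, so $P\cdot H=O(1/N)$ by \eqref{ineq}. For a $\pi$-exceptional curve $E$, Corollary \ref{negative} gives $P\cdot E\ge-O(1/N)$. There is an ample divisor of the form $lH-\sum l_EE$ with $l_E>0$, so $X$ is good. Contractions are handled by the projection formula. For the exceptional curve $E$ of a blowup on a small curve, Proposition \ref{curve} gives $P\cdot E\ge-O(1/N)$, and we conclude as before.
\end{proof}

\subsection{The generic fibre of a ruling}
Let $Y$ be good, and let $f:Y\to C$ be a morphism to a curve whose general fibre $F$ is $\PP^1$. Put $\kappa=k_p(C)$. We identify the horizontal curves on $Y$ with the closed points of the generic fibre $\PP^1_\kappa$.

\begin{propn}\label{fibre}
The horizontal part of $\Delta$ is $(1-1/N)Q_h$, where $Q_h$ is an integral divisor with $Q_h\cdot F=2$. Its components are totally ramified. If $Q_h$ is not reduced, then its residue extension is purely inseparable.
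\end{propn}
\begin{proof}
By Proposition \ref{psef} and goodness,
\begin{equation}\label{deltaF}
2-2/N\le\Delta\cdot F\le2+O(1/N).
\end{equation}
So there are at most four ramified geometric points, and they are separable over $\kappa$.

Suppose that some ramified point has inseparable degree $q>1$. By Proposition \ref{wild} its coefficient is at least $2-2/p$, so it is rational and is the only ramified point. Since $q\le e\le N$, \eqref{deltaF} gives $2q-2\le d'\le2q+O(1)$. As $q\ge p$ is large, Proposition \ref{wild} forces $d'=2q-2$. Then $\Delta\cdot F=2-1/q-1/e$, and \eqref{deltaF} gives $q=e=N$.

Now suppose that all residue extensions are separable, so that each coefficient is $1-1/e$. Assume that at most one geometric point has unbounded $e$. A separable extension $\kappa'/\kappa$ of bounded degree, containing the Galois closures of the other residue extensions, splits the algebra at the other points. The discriminant over $\kappa'$ then has degree less than one. By Proposition \ref{psef}, applied to a ruled surface with base field $\kappa'$, the algebra $\DD\otimes_\kappa\kappa'$ is split. So $N$ is bounded, a contradiction.

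Thus two geometric points have unbounded indices $e_1,e_2$. By \eqref{deltaF} there is no third point, and $1/e_1+1/e_2\le2/N$. Hence $e_1=e_2=N$.
\end{proof}

We next describe $\DD$. Let $\A_\eta$ be a maximal order on $\PP^1_\kappa$, and let $\II$ be a fractional two-sided ideal. The Serre dual of $\II$ is a lattice whose norm divisor has degree
\[N(\Delta\cdot F-2)-\deg\nu(\II)=-2-\deg\nu(\II).\]
If $\deg\nu(\II)\ge0$, this dual has no sections, as one sees by taking norms. Riemann-Roch then gives
\begin{equation}\label{curveRR}
H^1(\II)=0,\qquad\dim_\kappa H^0(\II)=N(1+\deg\nu(\II)).
\end{equation}
In particular $L=H^0(\A_\eta)$ is a division algebra of dimension $N$ over $\kappa$. It is a field by Tsen's theorem.

Fix a ramified point $x$, and put $\EE_j=H^0(\JJ_x^{-j})$ and $\EE=\bigcup_j\EE_j$. This ring has quotient ring $\DD$. By \eqref{curveRR}, $\EE_j$ has dimension $1+j\deg x$ over $L$, and the residue field at $x$ has degree $\deg x$ over $L$. There are two cases.

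\textit{The point $x$ is rational.} Then $\EE$ is an Ore extension $L[t;\sigma,\delta]$. If $Q_h$ is not reduced, then $L/\kappa$ is purely inseparable, so $\sigma=1$ and $\delta\ne0$. As $L$ has transcendence degree one, $\delta^p\in L\delta$, and so
\begin{equation}\label{Np}
N=p\quad\text{if $Q_h$ is not reduced.}
\end{equation}

\textit{The point $x$ has degree two.} Let $\tilde\kappa=\kappa(x)$, with Galois involution $\iota$. Over $\tilde\kappa$ the point splits into two totally ramified points $x_1,x_2$. The field $\tilde L=L\otimes_\kappa\tilde\kappa$ is the residue field at $x_1$, and hence at $x$. By \eqref{curveRR}, $H^0(\JJ_{x_1}^{-j}\JJ_{x_2}^{j})$ is one-dimensional over $\tilde L$ for each integer $j$. Choosing a generator $t$ for $j=1$, we get
\begin{equation}\label{dihedral}
\EE=\tilde L[t^{\pm1};\sigma]^\iota,\qquad\iota(t)\in\tilde Lt^{-1},\qquad\iota\sigma\iota=\sigma^{-1},
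\end{equation}
where $\sigma$ has order $N$.

\subsection{The whole surface}

\begin{theorem}\label{anti}
On $X$, and on its blowup at a point of a small curve, we have $\Delta=(1-1/N)Q$ for an effective integral divisor $Q\equiv-K_X$. Every component of $Q$ is totally ramified.
\end{theorem}
\begin{proof}
We first find one good surface with this property. By Lemmas \ref{small} and \ref{good} we can pass from $X$ to a good $\PP^1$-bundle $Y\to C$, blowing up once if $X=\PP^2$. Write $K_Y+Q_h\equiv-lF$. The coefficients of the ramified fibres add up to $l+O(1/N)$, so $l\ge0$. If $l=0$, no fibre is ramified and we are done. Elementary transformations centred on small curves preserve goodness.

If $Q_h$ is reduced and $C$ is irrational, then $1-l=p_a(Q_h)\ge1$, so $l=0$.

If $Q_h=2S$, then $N=p$ by \eqref{Np}, so every ramified curve is small. If $l>0$, there is a ramified fibre. An elementary transformation at a point of this fibre outside $S$ lowers $l$ by one. We thus reach $l=0$.

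If $Q_h$ is reduced and $C$ is rational, then $Q_h$ is not contained in the negative section. Elementary transformations at points of $Q_h$ outside that section lead to $\PP^1\times\PP^1$. There we apply Proposition \ref{fibre} to both rulings.

It remains to carry the property back to $X$, through the same good surfaces. It is clearly preserved by contractions. Suppose that it holds on $Y$, and that $Y_1\to Y$ is a blowup with $Y_1$ good and exceptional curve $E$. If the centre were outside $Q$, then $E$ would be unramified and $P\cdot E=-1+1/N$, contrary to goodness. So the centre is on $Q$, and Proposition \ref{curve} with $n'=1$ gives $P\cdot E\ge0$. On the other hand $P$ is numerically a multiple of $E$, and the multiple is nonnegative by Proposition \ref{psef}. Hence $P\equiv0$. So $\Delta=(1-1/N)Q_1$ on $Y_1$, where $Q_1\equiv-K_{Y_1}$ is the pullback of $Q$ minus $E$.

Let $\mu$ be the coefficient of $E$ in $Q_1$, and suppose that $\mu>0$. We must show that $n_E=1$. From $d_En_E=\mu(N-1)$ and $n_E\mid N$ we get $n_E\mid\mu$. As $\mu$ is bounded, we are done if $N$ is a power of $p$. Otherwise $\DD$ has a primary component of degree $N'>1$ prime to $p$. Its discriminant is at most $(1-1/N')(Q_1)_{\mathrm{red}}$. Proposition \ref{psef} for this component shows that $(Q_1)_{\mathrm{red}}-Q_1$ is pseudo-effective. So $Q_1$ is reduced and $\mu=1$.
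\end{proof}

\begin{cor}\label{domain}
For almost all $p$ we have $s=1$.
\end{cor}
\begin{proof}
We have $N(K_X+\Delta)\equiv K_X$, so $b=-\frac12sK_X\cdot H$ by Proposition \ref{normal}. Since $K_X\cdot H<0$, the inequality \eqref{bbound} forces $s=1$.
\end{proof}

\section{Lifting the ruling}

If $X=\PP^2$, we replace it by its blowup at a point of a small curve, chosen generally for each $p$. We continue to write $\pi:X\to X'$. Now $X$ has a ruling $f:X\to C$.

\subsection{Euler characteristics}

\begin{lemma}\label{h1}
Let $\A$ be a maximal order on $X$, let $\II$ be a product of powers of the ideals $\JJ_E$ for components $E$ of $Q$, and let $E$ be such a component. Then
\[h^1(\II/\II\JJ_E)\le\max\big(0,(K_X+E-\nu(\II))\cdot E+1\big).\]
\end{lemma}
\begin{proof}
Write $\II^\vee=\mathcal{H}om(\II,\omega_X)$. By Serre duality, the left side is $h^0(\II'/\II'\JJ_E)$ with $\II'=(\II\JJ_E)^\vee$. We have $\nu(\II')=N(K_X+\Delta)+E-\nu(\II)\equiv K_X+E-\nu(\II)$. The reduced norm induces a homogeneous polynomial map
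\[H^0(\II'/\II'\JJ_E)\to H^0(E,\cO(\nu(\II'))|_E).\]
It vanishes only at zero because $E$ is totally ramified. Now apply Lemma \ref{tsen}.
\end{proof}

\begin{propn}\label{chi}
There is a maximal order $\A$ on $X$, containing the image of $\pi^*\A'$, such that $\chi(\A)$ is bounded below.
\end{propn}
\begin{proof}
Any such order has $\pi_*\A=\A'$, as $\A'$ is reflexive. By Proposition \ref{normal}, it suffices to choose $\A$ so that $R^1\pi_*\A$ has bounded length. The choice is made at the generic points of the exceptional curves, so we may work over the completion of $X'$ at a point $y$. There are three cases.

Suppose that the exceptional fibre lies in $Q$. Choose an effective exceptional divisor $G$ that is negative on each exceptional curve. Add the components of $G$ one at a time, periodically, to get divisors $G_j$, and ideals $\II_j$ with $\nu(\II_j)=-G_j$. By the theorem on formal functions, the length of $R^1\pi_*\A$ is at most $\sum_jh^1(\II_j/\II_{j+1})$. By Lemma \ref{h1}, the terms are bounded, and they vanish beyond an index independent of $p$.

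Suppose that $\pi$ is the minimal resolution, and that some exceptional curve $E$ is not in $Q$. Then $0\le K_X\cdot E=-Q\cdot E\le0$. By connectedness the whole fibre is disjoint from $Q$, and $y$ is a rational double point. A maximal order is Azumaya along the fibre. It splits on the fibre by Tsen's theorem, and the splitting lifts to the completion because the fibre has dimension one. So the completion of $\A'$ is $\End M$ for a reflexive module $M$. By \cite{AV}, $\tilde M=\pi^*M/\text{torsion}$ is locally free and generated by sections, and $R^1\pi_*\tilde M^*=0$. Take $\A=\mathcal{E}nd\,\tilde M$. This is a quotient of a sum of copies of $\tilde M^*$, so $R^1\pi_*\A=0$.

Finally, suppose that $\pi$ is the blowup of a general point $y$ on a reduced component of $Q\subset\PP^2$. The residue extension along this component is separable by Proposition \ref{wild}. So the completion of $\A'$ at $y$ is the standard hereditary order in $M_N(\hat\cO_y)$, with entries $\cO$ and $\cO(-Q)$. Take $\A=M_N(\cO)$ at the exceptional curve $E$. The entries of $\A$ are then line bundles of degree $0$ or $-1$ on $E$, so $R^1\pi_*\A=0$.
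\end{proof}

We fix this order, and use the notation of Section 6.1 for its generic fibre. By \eqref{curveRR}, the sheaves $R^1f_*\JJ_x^{-j}$ are torsion for $j\geq0$. So Lemma \ref{h1} and Proposition \ref{chi} show that
\begin{equation}\label{push}
\chi(f_*\JJ_x^{-j})\text{ is bounded below, for each fixed }j\ge0.
\end{equation}
The sheaf $f_*\A$ is the structure sheaf of an integral curve $C'$, finite over $C$, with function field $L$. By \eqref{push} it has bounded arithmetic genus, so it is the reduction of a complex curve. Let $K$ be the function field of that curve. Then $K$ consists of the elements of the ultraproduct $L^*$ which have bounded degree as functions on $C'$.

\subsection{Elements of bounded complexity}

\begin{lemma}\label{bounded}
Let $y=(y_p)\in\Sigma^*$. Suppose that $1$ and $y_p$ lie in a left $\A$-lattice $\cL$ such that $\nu(\cL)$ has bounded degree. Then $y\in D$.
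\end{lemma}
\begin{proof}
On $X'$, the effective divisor $\nu(\cL)$ is contained in a member of $|lH|$ for some bounded $l$. The norms of the elements of $V_p^n+V_p^ny_p$ are sections of $nH+\nu(\cL)$. As $\Sigma$ is a division algebra, Lemma \ref{tsen} bounds the dimension of this space by $h^0((n+l)H)=\frac12an^2+O(n)$. This is less than $2h(n)$ for some fixed $n$. Hence $V^n\cap V^ny\ne0$.
\end{proof}

Let $\tilde Q$ be the smooth curve whose function field is the residue field at $x$. Let $\tilde K$ be the field of elements of the ultraproduct of the $k_p(\tilde Q)$ which have bounded degree. It contains $K$, and $\tilde K\cap L^*=K$. If $\deg x=1$ then $\tilde K=K$. Put
\[\Lambda=D\cap\bigcup_j\EE_j^*,\]
where $\EE_j^*$ is the ultraproduct of the $\EE_j$. This ring is filtered by the order of pole at $x$.

\begin{propn}\label{lambda}
\begin{enumerate}
\item If $y\in D$ has no zero or pole at $x$, then its residue lies in $\tilde K$.
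\item The elements of $\Lambda$ of order zero form the field $K$, and $\Lambda$ has an element of order one.
\item Every element of $V$ has the form $w_1w_2^{-1}$ with $w_1,w_2\in\Lambda$.
\end{enumerate}
\end{propn}
\begin{proof}
(1) Write $y=y_1y_2^{-1}$ with $y_1,y_2\in V^n$. For $\lambda\in k_p$, the function $\Nrd(y-\lambda)=\Nrd(y_1-\lambda y_2)/\Nrd(y_2)$ has bounded degree on $X$. Its restriction to the curve $x$ is the norm from $\tilde Q$ of $\bar y-\lambda$, where $\bar y$ is the residue. For general $\lambda$, this norm has the same degree as $\bar y$. So $\bar y$ has bounded degree.

(2) Let $\fd$ be an effective divisor of degree $l$ on $C'$, with general support. Put $W_j=H^0(C',f_*\JJ_x^{-j}\otimes\cO(\fd))\subset\EE_j$. By \eqref{push},
\begin{equation}\label{W}
\dim W_j\ge(1+j\deg x)l-C_j,
\end{equation}
with $C_j$ independent of $p$ and $l$. The space $W_j$ lies in the left lattice $\JJ_x^{-j}\cO(\fd)$, which contains $1$. The norm divisor of this lattice is $j$ times the curve $x$, plus $l$ fibres. By Lemma \ref{bounded}, for fixed $j$ and $l$ the ultraproduct of the $W_j$ lies in $\Lambda$.

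Taking $j=0$ and $l$ large gives $K\subset\Lambda$. By (1), $D\cap L^*=K$. Moreover $W_1\cap L=W_0$ has dimension at most $l+1$, so \eqref{W} gives an element of order one.

(3) Let $v\in V$. By Proposition \ref{limit}, $1$ and $v$ lie in a right lattice with norm divisor $mH$. So the norms of the elements of $W_j+vW_j$ are sections of $mH+jx$ plus $l$ fibres. Restricting to these fibres, and using Lemma \ref{tsen}, we get
\[\dim(W_j+vW_j)\le(mH\cdot F+j\deg x+1)l+C_j',\]
with $C'_j$ independent of $p$ and $l$. Choose $j>mH\cdot F$, and then $l$ large. By \eqref{W}, $W_j\cap vW_j\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that $\deg x=1$, and let $t\in\Lambda$ have order one. By Proposition \ref{lambda}(1), an element of $\Lambda$ of order $j$ differs from an element of $Kt^j$ by one of lower order. The same holds with $t^jK$. Hence $\Lambda$ is an Ore extension $K[t;\sigma,\delta]$ with $\sigma$ an automorphism. By Proposition \ref{lambda}(3), $D$ is its quotient ring. If $\sigma\ne1$, a change of the variable $t$ removes $\delta$. As $D$ is not PI, we are in case (1) or (2) of the theorem.

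Now suppose that $\deg x=2$, and use \eqref{dihedral}. The field $\tilde K$ is stable under $\sigma$ and $\iota$, and $\tilde K^\iota=K$. The automorphism $\sigma$ does not commute with $\iota$, so it does not preserve $L$. Since finitely many elements of $K$ generate $L$ for almost all $p$, we have $\sigma(K)\not\subset K$. So $[\tilde K:K]=2$ and $\tilde K=K\sigma(K)$. In the same way, $\sigma$ has infinite order on $\tilde K$, because its order $N$ on $\tilde L$ is unbounded.

Choose $\xi\in K$ with $\sigma^2(\xi)\ne\xi$. The commutator of $\xi$ with an element of $\Lambda$ of order one has no term of degree zero in $t$. After rescaling $t$, it has the form $u=t+\iota(t)$. Then
\[KuK=\{\alpha t+\iota(\alpha t)\mid\alpha\in\tilde K\}\subset\Lambda.\]
Put $\gamma=t\,\iota(t)\in\tilde L^*$. For $\alpha\in\tilde K$ we have
\[(\alpha t+\iota(\alpha t))u=\big(\alpha t^2+\iota(\alpha t^2)\big)+\big(\alpha\gamma+\iota(\alpha\gamma)\big).\]
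Taking the commutator with $\xi$ shows that $\alpha t^2+\iota(\alpha t^2)\in\Lambda$ for all $\alpha\in\tilde K$. Hence $\alpha\gamma+\iota(\alpha\gamma)\in D\cap L^*=K$ for all such $\alpha$, and so $\gamma\in\tilde K$.

The ring $\tilde K[t^{\pm1};\sigma]$ is therefore stable under $\iota$. The elements $(\alpha t+\iota(\alpha t))u^{j-1}$ lie both in its fixed ring and in $\Lambda$, and have leading term $\alpha t^j$. By Proposition \ref{lambda}(1), these are all the leading terms that occur in $\Lambda$. Induction on the order gives $\Lambda=\tilde K[t^{\pm1};\sigma]^\iota$. By Proposition \ref{lambda}(3) and \cite[Theorem 5.3]{Mo}, it follows that $D=\tilde K(t;\sigma)^\iota$.

The element $\gamma$ is fixed by the involution $\sigma\iota$. By Tsen's theorem there is $\alpha\in\tilde K$ with $\alpha\,\sigma\iota(\alpha)\gamma=1$. Replacing $t$ by $\alpha t$, we may assume that $\iota(t)=t^{-1}$.

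Since $\sigma$ has infinite order, $\tilde K$ has genus at most one. In genus one, the relation $\iota\sigma\iota=\sigma^{-1}$ puts us in case (3) of the theorem. In genus zero there is a coordinate $y$ with either $\sigma(y)=qy$ and $\iota(y)=y^{-1}$, or $\sigma(y)=y+1$ and $\iota(y)=-y$. In the first case the fixed ring is again the quotient ring of the quantum plane \cite[Section 13.6]{SV}, which is of type (1). In the second, $\tilde K(t;\sigma)$ is the quotient ring of the differential operators on $\C(t)$, with $y=-t\,d/dt$, and $\iota$ is induced by $t\mapsto t^{-1}$. The fixed ring is then the quotient ring of the differential operators on $\C(t+t^{-1})$, which is of type (2). \qed

\begin{thebibliography}{99}

\bibitem{Ar} M. Artin, \textit{Some problems on three-dimensional graded domains}, in: Representation theory and algebraic geometry, London Math. Soc. Lecture Note Ser. 238, Cambridge Univ. Press, 1997, 1--19.

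\bibitem{AdJ} M. Artin and A. J. de Jong, \textit{Stable orders over surfaces}, preprint.

\bibitem{AS} M. Artin and J. T. Stafford, \textit{Semiprime graded algebras of dimension two}, J. Algebra 227 (2000), 68--123.

\bibitem{ATV} M. Artin, J. Tate and M. Van den Bergh, \textit{Modules over regular algebras of dimension 3}, Invent. Math. 106 (1991), 335--388.

\bibitem{AV} M. Artin and J.-L. Verdier, \textit{Reflexive modules over rational double points}, Math. Ann. 270 (1985), 79--82.

\bibitem{Be1} J. P. Bell, \textit{A dichotomy result for prime algebras of Gelfand-Kirillov dimension two}, J. Algebra 324 (2010).

\bibitem{Be2} J. P. Bell, \textit{Filtered deformations of commutative algebras of Krull dimension two}, Math. Z. (2023).

\bibitem{BS} J. P. Bell and A. Smoktunowicz, \textit{Rings of differential operators on curves}, Israel J. Math. 192 (2012).

\bibitem{BK} A. Belov-Kanel and M. Kontsevich, \textit{Automorphisms of the Weyl algebra}, Lett. Math. Phys. 74 (2005), 181--199.

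\bibitem{CI} D. Chan and C. Ingalls, \textit{The minimal model program for orders over surfaces}, Invent. Math. 161 (2005), 427--452.

\bibitem{CN1} D. Chan and A. Nyman, \textit{Non-commutative Mori contractions and $\PP^1$-bundles}, Adv. Math. 245 (2013), 327--381.

\bibitem{CN2} D. Chan and A. Nyman, \textit{Species and non-commutative $\PP^1$'s over non-algebraic bimodules}, arXiv:1510.04626.

\bibitem{CN3} D. Chan and A. Nyman, \textit{Three-periodic helices on elliptic curves and their associated regular algebras}, arXiv:2604.21900.

\bibitem{LT} N. Lauritzen and J. F. Thomsen, \textit{Bimodule duality and Artin's problem for skew field extensions}, arXiv:2610.15469.

\bibitem{MR} J. C. McConnell and J. C. Robson, \textit{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem{Mo} S. Montgomery, \textit{Fixed rings of finite automorphism groups of associative rings}, Lecture Notes in Math. 818, Springer, 1980.

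\bibitem{Pr} A. Premet, \textit{Modular Lie algebras and the Gelfand-Kirillov conjecture}, arXiv:0907.2500.

\bibitem{PV} D. Presotto and M. Van den Bergh, \textit{Noncommutative versions of some classical birational transformations}, arXiv:1410.5207.

\bibitem{Ra} E. M. Rains, \textit{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.

\bibitem{Ra2} E. M. Rains, \textit{Filtered deformations of elliptic algebras}, preprint, 2021.

\bibitem{Re} I. Reiner, \textit{Maximal orders}, Academic Press, 1975.

\bibitem{Ry} J. Ryder, \textit{Complements of the point schemes of noncommutative projective lines}, arXiv:2502.15175.

\bibitem{SSW} L. W. Small, J. T. Stafford and R. B. Warfield, \textit{Affine algebras of Gelfand-Kirillov dimension one are PI}, Math. Proc. Cambridge Philos. Soc. 97 (1985), 407--414.

\bibitem{SV} J. T. Stafford and M. Van den Bergh, \textit{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. 38 (2001), 171--216.

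\bibitem{VdB} M. Van den Bergh, \textit{A translation principle for the four-dimensional Sklyanin algebras}, J. Algebra 184 (1996), 435--490.

\bibitem{Zh} J. J. Zhang, \textit{Twisted graded algebras and equivalences of graded categories}, Proc. London Math. Soc. 72 (1996), 281--311.

\end{thebibliography}

\end{document}
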